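\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\inv}{^{-1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ad}{\mathop{\mathrm{ad}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
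\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title{The discrete cocycles of a homogeneous action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all measurable cocycles, with values in an arbitrary countable
group, over the ergodic homogeneous actions of a simple Lie group of real rank
at least three. They all come from homomorphisms of the lattice defining the
homogeneous space. This follows from a general theorem that extends a cocycle
from a subgroup to any simply connected Lie group acting on the same
probability space. We obtain in particular cocycle superrigidity for
$\Z^n\rtimes\SL_n(\Z)$ acting on $\R^n$, $n\geq 3$, for the lattices of
$\SL_n(\R)$ acting on $\R^n$, $n\geq 4$, and for their actions on the universal
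cover of every partial flag manifold, $n\geq 5$. For countable targets, this
extends the results of S.~Popa and S.~Vaes. As an application, the
classification problems for irrational tori of ranks $n$ and $n+1$ are Borel
incomparable when $n\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}

R.~Zimmer's superrigidity theorem \cite{ZIMMER} describes the cocycles of an
ergodic action of a higher rank simple Lie group when the target is an algebraic
group. For an arbitrary countable target the theorem gives no information, and
one has to use the nature of the action, as S.~Popa did for Bernoulli shifts
\cite{POPA}. The problem considered here is to find all such cocycles for
\emph{homogeneous} actions, that is, for a subgroup $S\subset G$ acting on the
quotient of $G$ by a lattice $\Delta$. Every homomorphism defined on $\Delta$
gives a cocycle, and the question is whether there are any others.

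Answers are known when the action, or its square, has many symmetries. This is
the case for profinite and compact actions (A.~Ioana \cite{IOANA}, A.~Furman
\cite{FURMANSURVEY}), and for several actions of dense subgroups (Ioana
\cite{IOANA2}, D.~Drimbe and S.~Vaes \cite{DRIMBEVAES}). The work closest to
ours is that of Popa and Vaes \cite{POPAVAES}. They settled the affine action of
$\Z^n\rtimes\SL_n(\Z)$ on $\R^n$ for $n\geq5$, and the linear action of a
lattice of $\SL_n(\R)$ on $n\times k$ matrices for $n\geq 4k+1$, with
consequences for flag manifolds in the same range. To our knowledge the general
problem has remained open, even for $\SL_3(\Z)$ acting on the torus $T^3$, or
for one lattice of $\SL_n(\R)$ acting on the quotient by another.

In this paper we solve it for every ergodic homogeneous action of a simple group
of real rank at least three: there are no other cocycles
(Theorem~\ref{HOMOG}). Our main tool is an extension theorem
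(Theorem~\ref{MAIN}), valid on any probability space. It also lowers the two
bounds above to $n\geq3$ and $n\geq k+3$, and it covers all partial flag
manifolds for $n\geq5$. In rank two we treat only a class of actions of
$\SL_3(\R)$. Our targets are always countable, whereas \cite{POPAVAES} allows
some non-discrete ones.

The method comes from the computation of the diffeomorphism group of a leaf
space $G/\Gamma$ by G.~Hector, E.~Mac\'{\i}as-Virg\'os and A.~Sotelo-Armesto
\cite{HMS}. They observe that two local lifts differ by a continuous map into a
totally disconnected group, hence by a constant. It follows that local lifts
glue over a simply connected group, and that the resulting lift is affine. We
regard a cocycle as a lift too. The group of ambiguities is now connected, but
ergodicity cuts it down to discrete subgroups, and in each of these their
argument applies. In the last section we return to the leaf spaces of
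\cite{HMS} and compare their classification problems in different ranks.

\section{Cocycles}

Throughout the paper $\Lambda$ is a countable discrete group and measure spaces
are standard. We identify maps that agree almost everywhere.

\begin{defi}
Let a locally compact second countable group $H$ act on $(X,\mu)$ preserving the
measure class. A \emph{cocycle} is a measurable map
$\alpha\colon H\times X\to\Lambda$ such that, for all $h,h'\in H$,
$$\alpha(hh',x)=\alpha(h,h'x)\,\alpha(h',x)\quad\text{for almost every }x.$$
It is \emph{cohomologous} to the cocycles $b(hx)\alpha(h,x)b(x)\inv$, where
$b\colon X\to\Lambda$ is measurable. The action is \emph{cocycle superrigid} if
every cocycle, with values in any countable group, is cohomologous to a
homomorphism.
\end{defi}

\subsection{Cocycles as lifts}\label{LIFTS}
Let a connected Lie group $G$ act on a probability space $(X,\mu)$ preserving
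the measure. The group $\cB$ of measurable maps $X\to\Lambda$ is Polish for the
bi-invariant metric
$$d(b,b')=\mu\{x\colon b(x)\neq b'(x)\}.$$
The formula $(gb)(x)=b(g\inv x)$ defines a continuous isometric action of $G$
on $\cB$. Hence $\cE=\cB\rtimes G$ is a Polish group. We denote by
$p\colon\cE\to G$ the projection.

Given a morphism of Lie groups $\iota\colon H\to G$, a \emph{lift} of $H$ is a
continuous homomorphism $\sigma\colon H\to\cE$ with $p\sigma=\iota$. Since
measurable homomorphisms are continuous, the formula
$$\sigma(h)=\bigl(x\mapsto\alpha(h,h\inv x),\ \iota(h)\bigr)$$
identifies the cocycles of $H$ with its lifts. Cohomologous cocycles correspond
to lifts that are conjugate under $\cB$.

\subsection{Two classical facts}
The first one is the Mautner phenomenon \cite{MOORE}.

\begin{prop}\label{MAUTNER}
Let a connected Lie group with simple Lie algebra $\s$ act ergodically on a
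probability space, preserving the measure, and let $0\neq y\in\s$. If $\ad y$
is diagonalizable over $\R$, then $\exp y$ is ergodic. If $\ad y$ is nilpotent,
then the flow $\exp(\R y)$ is ergodic.
\end{prop}

The second one is the relative property (T) of Kazhdan
\cite[\S\S1.4--1.5]{BHV}. Its proof uses only the action on the dual of the
abelian normal subgroup, so it is unaffected by passing to a covering group.

\begin{prop}\label{RELT}
Let $\fu$ be the irreducible $\fsl_2(\R)$-module of dimension $2$ or $3$. Let
$R$ be the simply connected group with Lie algebra $\fsl_2(\R)\ltimes\fu$, and
let $U=\exp\fu$. There are a compact set $C\subset R$ and a constant $\kappa$
such that, in any unitary representation of $R$, every vector $\xi$ lies within
distance $\kappa\max_{r\in C}\|r\xi-\xi\|$ of the space of $U$-invariant
vectors.
\end{prop}

\section{Thin subgroups and gluing of lifts}

We keep the notation of Subsection~\ref{LIFTS}.

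\begin{defi}
A subgroup $\cT\subset\cE$ is \emph{thin} if $\cT\cap\cB$ is discrete.
\end{defi}

\begin{lemm}\label{THIN}
The following subgroups of $\cE$ are thin:
\begin{enumerate}
\item the centralizer of a subgroup whose projection to $G$ is ergodic;
\item for any $e\in\cE$ such that $p(e)$ is ergodic, the subgroup
$$\cT(e)=\{q\in\cE\colon e^kqe^{-k}\text{ converges as }k\to+\infty\}.$$
\end{enumerate}
\end{lemm}

\begin{proof}
Conjugation by $e\in\cE$ moves the set $\{x\colon b(x)\neq1\}$ by the
transformation $p(e)$. So if $b\in\cB$ lies in the centralizer in (1), this set
is null or conull, that is, $b=1$ or $d(b,1)=1$.

For (2), let $b\in\cT(e)\cap\cB$ and $b_k=e^kbe^{-k}$. Conjugation by $e$ is an
isometry of $\cB$, so $d(b_k,b_{k+1})$ does not depend on $k$. It tends to
zero, hence $b$ commutes with $e$ and (1) applies.
\end{proof}

The next result is the lifting argument of \cite[\S\S3--4]{HMS}, with
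$\cT\cap\cB$ in the role of the totally disconnected group.

\begin{prop}\label{GLUE}
Let $\cT\subset\cE$ be a thin subgroup.
\begin{enumerate}
\item Let two continuous maps from a connected space into $\cT$ have the same
projection to $G$. If they agree at one point, they agree everywhere.
\item Let $\lambda_j\colon\R\to\cT$ be any family of continuous one-parameter
subgroups, with $p\lambda_j(t)=\exp(tv_j)$. Let $\fm\subset\g$ be the
subalgebra generated by the $v_j$, and $M$ the simply connected group with Lie
algebra $\fm$. Then there is a lift $\sigma\colon M\to\cT$ such that
$\sigma(\exp tv_j)=\lambda_j(t)$ for all $j$ and $t$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The quotient of the two maps is continuous and takes values in the discrete
group $\cT\cap\cB$.

(2) Conjugate the $\lambda_j$ by the elements of the group that they generate.
We get continuous one-parameter subgroups of $\cT$. The infinitesimal
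generators of their projections lie in $\fm$, and span a subspace that contains
every $v_j$ and is stable under every $\ad v_j$. Hence they span $\fm$. Choose
a basis $w_1,\dots,w_r$ among them, with corresponding subgroups
$\nu_1,\dots,\nu_r$, and put
$$\sigma(\exp t_1w_1\cdots\exp t_rw_r)=\nu_1(t_1)\cdots\nu_r(t_r).$$
This defines a continuous map near the identity of $M$. For $g,g'$ in a small
connected neighbourhood of the identity, (1) gives
$\sigma(gg')=\sigma(g)\sigma(g')$. As $M$ is simply connected, $\sigma$ extends
to a continuous homomorphism $M\to\cT$. The last assertion follows from (1)
again.
\end{proof}

\section{The extension theorem}

\begin{theo}\label{MAIN}
Let a connected simply connected Lie group $G$ act on a probability space $X$,
preserving the measure. Let $S\subset H\subset G$ be connected Lie subgroups,
with $S$ ergodic on $X$. Suppose that one of the following conditions holds:
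\begin{enumerate}
\item[(a)] $\s$ is simple, of real rank at least $3$;
\item[(b)] $\s\cong\fsl_3(\R)$, and the $\s$-module $\g/\s$ is a direct sum of
modules of the form $\Sym^d(\R^3)$ or $\Sym^d(\R^3)^*$, $d\geq0$.
\end{enumerate}
Then every cocycle $H\times X\to\Lambda$ is the restriction of a unique cocycle
$G\times X\to\Lambda$.
\end{theo}

We reach it through three lemmas. They do not involve $S$, and are proved in the
following setting:

\begin{itemize}
\item[$(*)$] $H$ is a connected Lie subgroup of $G$ and $\sigma$ is a lift of
$H$. Moreover $\fa\subset\h$ is an abelian subalgebra with $\dim\fa\geq2$, such
that $\ad\fa$ is diagonalizable over $\R$ on $\g$ and $\exp a$ is ergodic for
every nonzero $a\in\fa$.
\end{itemize}

Write $\g=\bigoplus_\chi\g_\chi$ for the weight decomposition, the zero weight
being included. For $a\in\fa$ put $\hat a=\sigma(\exp a)$. If $a\neq0$, the
group $\cT_a=\cT(\hat a)$ is thin by Lemma~\ref{THIN}.

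\subsection{Liftable vectors}

\begin{defi}
A weight vector $v\in\g_\chi$ is \emph{liftable} if there is a continuous
one-parameter subgroup $\lambda_v$ of $\cE$ such that
$$p\lambda_v(t)=\exp(tv),\qquad
\hat a\,\lambda_v(t)\,\hat a\inv=\lambda_v(e^{\chi(a)}t)\quad
\text{for all }a\in\fa,\ t\in\R.$$
We denote by $\fl$ the span of the liftable vectors.
\end{defi}

Such a subgroup lies in $\cT_a$ whenever $a\neq0$ and $\chi(a)\leq0$. So
$\lambda_v$ is unique, by Proposition~\ref{GLUE}(1). The weight vectors of $\h$
are liftable, with $\lambda_v(t)=\sigma(\exp tv)$. Hence $\h\subset\fl$.

\begin{lemm}\label{SUBALG}
The space $\fl$ is a subalgebra, and all its weight vectors are liftable. For
every $a\neq0$, the simply connected group with Lie algebra
$$\fq_a=\bigoplus_{\chi(a)\leq0}\fl\cap\g_\chi$$
has a lift $\sigma_a$ such that $\sigma_a(\exp tv)=\lambda_v(t)$ for all weight
vectors $v\in\fq_a$.
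\end{lemm}

\begin{proof}
Let $\fm_a$ be the subalgebra generated by the liftable vectors whose weight
satisfies $\chi(a)\leq0$. It contains $\fa$, so it is spanned by weight
vectors. Proposition~\ref{GLUE}(2), applied to $\cT_a$, gives a lift $\sigma_a$
of the corresponding simply connected group, which agrees with $\sigma$ on
$\exp\fa$. Therefore every weight vector $v\in\fm_a$ is liftable, with
$\lambda_v(t)=\sigma_a(\exp tv)$.

Since $\dim\fa\geq2$, any two weights are simultaneously $\leq0$ at some
$a\neq0$. So the bracket of two liftable vectors is liftable, and so is their
sum if they have the same weight. It follows that $\fl$ is a subalgebra and
that $\fm_a=\fq_a$.
\end{proof}

\subsection{Integration}
We now assemble the lifts $\sigma_a$. The idea that, in higher rank, all
relations are consequences of those holding in parabolic subgroups goes back to
Steinberg and Tits. It was applied to H\"older cocycles by D.~Damjanovi\'c and
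A.~Katok \cite{DK}; see also \cite{VW}.

\begin{lemm}\label{INTEG}
The simply connected group $L$ with Lie algebra $\fl$ has a lift $\hat\sigma$
such that $\hat\sigma(\exp tv)=\lambda_v(t)$ for all weight vectors $v\in\fl$.
\end{lemm}

\begin{proof}
We work with germs at the identity of $L$. Let $Q_a$ be the local subgroup with
Lie algebra $\fq_a$. The lifts $\sigma_a$ and $\sigma_b$ agree on the local
subgroup with Lie algebra $\fq_a\cap\fq_b$, because this algebra has a basis of
weight vectors.

Since $\fq_a+\fq_{-a}=\fl$, every $g$ near the identity can be written as
$g=qq'$, with $q\in Q_a$ and $q'\in Q_{-a}$ small and depending continuously on
$g$. Two such expressions differ by moving a small element of
$Q_a\cap Q_{-a}$ from one factor to the other. Hence
$$s_a(qq')=\sigma_a(q)\,\sigma_{-a}(q')$$
defines a continuous germ $s_a$. It agrees with $\sigma_a$ on $Q_a$, and
\begin{equation}\label{LEFT}
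s_a(qg)=s_a(q)\,s_a(g)\qquad\text{for }q\in Q_a.
\end{equation}

If $b$ is close to $a$, every weight that is positive or negative at $a$ has the
same sign at $b$. Thus $\fq_b\subset\fq_a$ and $\fq_{-b}\subset\fq_{-a}$.
Writing $g=qq'$ with $q\in Q_b$ and $q'\in Q_{-b}$, we find $s_b(g)=s_a(g)$. So
the germ $s_a$ is a locally constant function of $a$. But $\fa\setminus\{0\}$
is connected, so all these germs are equal to a single one, $s$.

In particular \eqref{LEFT} holds for $s$ both when $q\in Q_a$ and when
$q\in Q_{-a}$. For $g'=qq'$ as above we obtain
$$s(g'g)=s(q)\,s(q')\,s(g)=s(g')\,s(g).$$
Thus $s$ is a continuous local homomorphism, and it extends to $L$. Every
weight vector of $\fl$ lies in some $\fq_a$, which gives the last assertion.
\end{proof}

\subsection{Existence of liftable vectors}
Let us call a subalgebra $\fr=\fsl_2(\R)\ltimes\fu$ of $\g$ \emph{admissible}
if $\fu$ is irreducible of dimension $2$ or $3$, both $\fr$ and $\fu$ are
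normalized by $\fa$, and $\exp\fu$ is ergodic. The first half of the next proof
is the local rigidity of discrete cocycles under property (T), due to Popa and
G.~Hjorth; see \cite{POPA,FURMAN,IOANA}. Its use along a commuting group
appears in \cite{FURMANSURVEY,IOANA2}.

\begin{lemm}\label{KAZH}
A weight vector $v\in\g$ that commutes with an admissible subalgebra
$\fr\subset\fl$ is liftable.
\end{lemm}

\begin{proof}
Let $R$ and $U$ be as in Proposition~\ref{RELT}, and let $\tau$ be the lift of
$R$ obtained from $\hat\sigma$. Put $g_t=(1,\exp tv)\in\cE$. Since
$[v,\fr]=0$, the map $\tau_t=g_t\tau g_t\inv$ is also a lift of $R$. As
$t\to0$, the elements $\tau_t(r)\tau(r)\inv\in\cB$ tend to $1$, uniformly for
$r$ in a compact set. Let $\alpha$ and $\alpha_t$ be the cocycles of $\tau$ and
$\tau_t$.

The measure preserving transformations
$$r(x,\ell)=\bigl(rx,\ \alpha(r,x)\,\ell\,\alpha_t(r,x)\inv\bigr)$$
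define a unitary representation of $R$ on $L^2(X\times\Lambda)$. The indicator
function $\xi$ of $X\times\{1\}$ satisfies
$$\|r\xi-\xi\|^2=2\,\mu\{x\colon\alpha(r,x)\neq\alpha_t(r,x)\}.$$
By Proposition~\ref{RELT}, there are vectors $\xi_t$, invariant under $U$ for
this representation, with $\|\xi_t-\xi\|\to0$. The set
$$\Bigl\{(x,\ell)\colon
|\xi_t(x,\ell)|^2>\tfrac12\sum_{\ell'}|\xi_t(x,\ell')|^2\Bigr\}$$
is $U$-invariant and has at most one point over each $x$. When $t$ is small, it
contains $(x,1)$ for all $x$ outside a set of small measure. As $U$ is ergodic,
it is then the graph of some $b_t\in\cB$, and $b_t\to1$. Invariance of the
graph means that $b_t\tau_t(u)b_t\inv=\tau(u)$ for $u\in U$.

Hence $\lambda(t)=b_tg_t$ belongs to the centralizer $\cC$ of $\tau(U)$, and
$\lambda(t)\to1$ as $t\to0$. By Lemma~\ref{THIN}, $\cC$ is thin. The elements
$\lambda(t)\lambda(t')\lambda(t+t')\inv\in\cC\cap\cB$ tend to $1$, so they are
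trivial for small $t,t'$. Therefore $\lambda$ extends to a continuous
one-parameter subgroup of $\cC$ that projects to $\exp(tv)$.

Finally, each $\hat a$ normalizes $\tau(U)$, hence also $\cC$. If $\chi$ is the
weight of $v$, then $\hat a\lambda(t)\hat a\inv$ and $\lambda(e^{\chi(a)}t)$
are continuous paths in $\cC$ with the same origin and the same projection.
They coincide by Proposition~\ref{GLUE}(1).
\end{proof}

\subsection{Proof of Theorem \ref{MAIN}}
In case (b), put $\s_0=\s$. In case (a), $\s$ contains a split simple
subalgebra of the same real rank \cite[Th\'eor\`eme 7.2]{BT}. Its Dynkin
diagram has a subdiagram of type $A_3$, $B_3$ or $C_3$, and
$\mathfrak{so}(3,4)\supset\mathfrak{so}(3,3)\cong\fsl_4(\R)$. So we can choose
$\s_0\subset\s$ isomorphic to $\fsl_4(\R)$ or to $\fsp_6(\R)$.

Let $\fa$ be a split Cartan subalgebra of $\s_0$, and let $\sigma$ be the lift
of $H$ defined by the given cocycle. By Proposition~\ref{MAUTNER} we are in the
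setting $(*)$. Write $\g$ as the direct sum of $\s_0$ and of irreducible
$\s_0$-modules. We claim that each of these modules $V$ has a nonzero vector
annihilated by an admissible subalgebra $\fr\subset\s_0$. In the three cases
below $\fu$ is spanned by root vectors, so $\exp\fu$ is ergodic by
Proposition~\ref{MAUTNER}.

\begin{enumerate}
\item Let $\s_0=\fsl_3(\R)$. A highest weight vector of $\Sym^d(\R^3)$ is
annihilated by the stabilizer $\fsl_2(\R)\ltimes\R^2$ of the first basis
vector. The dual modules are treated in the same way.
\item Let $\s_0=\fsl_4(\R)$, and let $V$ have highest weight
$(m_1,m_2,m_3,m_4)$. The restriction of $V$ to $\fsl_3(\R)$ contains all the
modules of highest weight $(k_1,k_2,k_3)$ with $m_i\geq k_i\geq m_{i+1}$
\cite[\S8.1]{GW}. The choice $(m_2,m_3,m_3)$ gives a symmetric power of $\R^3$,
and we are back in case (1).
\item Let $\s_0=\fsp_6(\R)$, and let $V$ have highest weight $(m_1,m_2,m_3)$.
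The restriction of $V$ to $\fsp_4(\R)$ contains all the modules of dominant
highest weight $(k_1,k_2)$ with $m_1\geq k_1\geq m_3$ and $m_2\geq k_2\geq0$
\cite[\S8.1]{GW}. Choose $(m_2,m_2)$. A highest weight vector of this module is
annihilated by the derived algebra $\fsl_2(\R)\ltimes\Sym^2(\R^2)$ of the
Siegel parabolic subalgebra.
\end{enumerate}

This proves the claim. The vectors of $V$ annihilated by $\fr$ form an
$\fa$-stable subspace, which therefore contains a nonzero weight vector. That
vector lies in $\fl$ by Lemma~\ref{KAZH}. Since $\fl$ is a subalgebra
containing $\s_0$, we get $V\subset\fl$. Hence $\fl=\g$.

Lemma~\ref{INTEG} now provides a lift $\hat\sigma$ of $G$. It agrees with
$\sigma$ on the one-parameter subgroups generated by the weight vectors of
$\h$, hence on $H$. Any lift of $G$ that extends $\sigma$ sends $\exp(tv)$ to
$\lambda_v(t)$ for every weight vector $v$, by the uniqueness of $\lambda_v$.
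So it is equal to $\hat\sigma$. \qed

\section{Homogeneous spaces}

\subsection{Duality}
A lattice $\Delta\subset G$ and a subgroup $H\subset G$ define two actions: that
of $H$ on $\Delta\backslash G$ and that of $\Delta$ on $G/H$. The following
standard argument passes from one to the other. We do not assume here that $G$
is simply connected. We write $\widetilde G$ for its universal cover,
$\widetilde\Delta$ for the preimage of $\Delta$, and $\widetilde H$ for the
connected subgroup of $\widetilde G$ with Lie algebra $\h$. If $H$ is closed,
then $\widetilde G/\widetilde H$ is the universal cover of $G/H$.

\begin{prop}\label{DUAL}
Let $H$ be closed, and suppose that every cocycle of $\widetilde H$ on
$\widetilde\Delta\backslash\widetilde G$ extends to $\widetilde G$. Then the
action of $\widetilde\Delta$ on $\widetilde G/\widetilde H$ is cocycle
superrigid. If $G/H$ is simply connected, so is the action of $\Delta$ on $G/H$
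cocycle superrigid.
\end{prop}

\begin{proof}
Assume first that $G=\widetilde G$ and $H=\widetilde H$. Let $c$ be a cocycle of
$\Delta$ on $G/H$. The group $\Delta\times G$ acts on $G$ by left and right
translations, and $c$ pulls back to a cocycle $C$ of $\Delta\times H$ that is
trivial on $H$.

Since $\Delta$ has a Borel fundamental domain, $C$ is cohomologous to a cocycle
$C'$ that is trivial on $\Delta$. Such a cocycle is a cocycle of $H$ on
$\Delta\backslash G$, so by hypothesis $C'$ extends to $\Delta\times G$. The
right action of $G$ is simply transitive, hence the extension is cohomologous
to a cocycle that is trivial on $G$. This last cocycle does not depend on the
point, so it is a homomorphism $\rho\colon\Delta\to\Lambda$.

Thus $C$ and $\rho$ are cohomologous by means of some $b\colon G\to\Lambda$.
Both are trivial on $H$, so $b$ is $H$-invariant, and $c$ is cohomologous to
$\rho$.

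For the last assertion, pull a cocycle of $\Delta$ back to $\widetilde\Delta$.
The kernel of $\widetilde\Delta\to\Delta$ acts trivially on
$G/H=\widetilde G/\widetilde H$, and the cocycle is trivial on it. Hence so is
$\rho$.
\end{proof}

\begin{theo}\label{HOMOG}
Let $\Delta$ be a lattice in a connected Lie group $G$. Let $S\subset H$ be
connected Lie subgroups such that $S$ is ergodic on $\Delta\backslash G$ and
satisfies condition {\rm(a)} or {\rm(b)} of Theorem~\ref{MAIN}.
\begin{enumerate}
\item Every cocycle of $\widetilde H$ on $\Delta\backslash G$ is cohomologous
to $\rho\circ\beta$. Here $\rho\colon\widetilde\Delta\to\Lambda$ is a
homomorphism, and $\beta$ is the $\widetilde\Delta$-valued cocycle defined by a
fundamental domain of $\widetilde\Delta$ in $\widetilde G$.
\item If $H$ is closed, the action of $\widetilde\Delta$ on the universal cover
of $G/H$ is cocycle superrigid. If moreover $G/H$ is simply connected, the same
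is true of the action of $\Delta$ on $G/H$.
\end{enumerate}
\end{theo}

\begin{proof}
By Theorem~\ref{MAIN}, the cocycles of $\widetilde H$ on
$\Delta\backslash G=\widetilde\Delta\backslash\widetilde G$ extend to
$\widetilde G$. The cocycles of a transitive action come from homomorphisms of
the stabilizer \cite[\S4.2]{ZIMMER}, which gives (1). Proposition~\ref{DUAL}
gives (2).
\end{proof}

\subsection{Actions of lattices}

\begin{coro}
Let $\Gamma$ be a lattice in a connected simply connected simple Lie group $S$
of real rank at least $3$. Let $\Delta$ be a lattice in a connected simply
connected Lie group $N$.
\begin{enumerate}
\item Let $j\colon S\to N$ be a morphism such that $j(\Gamma)$ is ergodic on
$N/\Delta$. Then the action of $\Gamma\times\Delta$ on $N$ by left and right
translations is cocycle superrigid.
\item Let $S$ act on $N$ by automorphisms, in such a way that $\Gamma$
preserves $\Delta$ and is ergodic on $N/\Delta$. Then the affine action of
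$\Delta\rtimes\Gamma$ on $N$ is cocycle superrigid.
\end{enumerate}
\end{coro}

\begin{proof}
In (1) take $G=S\times N$, and let $H$ be the graph of $j$. In (2) take
$G=N\rtimes S$ and $H=S$. In both cases $G/H\cong N$. The action of $H$ on the
quotient of $G$ by the lattice is induced from the action of $\Gamma$ on
$N/\Delta$, so it is ergodic. Apply Theorem~\ref{HOMOG}.
\end{proof}

In other words, a cocycle of $\Gamma$ on $N/\Delta$ becomes a homomorphism once
the action is lifted to the universal cover. Case (1) includes any two lattices
of $S$.

The next corollary was proved in \cite{POPAVAES} for $n\geq5$ in case (1), and
for $n\geq4k+1$ in case (2).

\begin{coro}\label{LINEAR}
The following actions are cocycle superrigid:
\begin{enumerate}
\item the affine action of $\Z^n\rtimes\SL_n(\Z)$ on $\R^n$, for $n\geq3$;
\item the linear action of any lattice of $\SL_n(\R)$ on the space of real
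$n\times k$ matrices, for $n\geq k+3$.
\end{enumerate}
\end{coro}

\begin{proof}
In (1) take $G=\R^n\rtimes\SL_n(\R)$ and $H=\SL_n(\R)$. In (2) take
$G=\SL_n(\R)$, and let $H$ be the stabilizer of the first $k$ basis vectors.
Then $G/H$ is the set of matrices of rank $k$. Its complement has codimension
$n-k+1\geq4$, so it is conull and simply connected.

In both cases $H$ is connected and contains a standard copy $S$ of $\SL_3(\R)$.
The module $\g/\s$ is a sum of copies of $\R^3$, of its dual and of the trivial
module. Moreover $\SL_n(\R)$ is ergodic on $\Delta\backslash G$; in case (1)
this is the ergodicity of $\SL_n(\Z)$ on $T^n$. So $S$ is ergodic by
Proposition~\ref{MAUTNER}, and Theorem~\ref{HOMOG} applies.
\end{proof}

\subsection{Flag manifolds}
The three lemmas can be applied repeatedly, and then $H$ need not contain a
simple subgroup of higher rank.

\begin{theo}\label{FLAG}
Let $\Delta$ be a lattice in $\SL_n(\R)$, $n\geq5$, and let $P$ be a proper
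parabolic subgroup. The action of $\widetilde\Delta$ on the universal cover of
$\SL_n(\R)/P$ is cocycle superrigid if and only if $P$ is not minimal.
\end{theo}

\begin{proof}
Suppose that $P$ is not minimal, and that it contains the upper triangular
matrices. Let $\sigma$ be a lift of $\widetilde P$ for the action on
$\Delta\backslash\SL_n(\R)$, and let $\fa$ be the diagonal subalgebra. By
Proposition~\ref{MAUTNER} we are in the setting $(*)$. Denote by $E_{ij}$ the
elementary matrices. The set
$$I=\{i\colon E_{i+1,i}\in\fl\}\subset\{1,\dots,n-1\}$$
is not empty. For $i\in I$ and $j\in\{1,\dots,n-1\}$ with $|i-j|\geq2$, put
$$\fu=\langle E_{i,j},E_{i+1,j}\rangle\ \text{ if }j>i,\qquad
\fu=\langle E_{j+1,i},E_{j+1,i+1}\rangle\ \text{ if }j<i.$$
Together with $E_{i,i+1}$ and $E_{i+1,i}$, this space generates an admissible
subalgebra of $\fl$, which commutes with $E_{j+1,j}$. So $j\in I$ by
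Lemma~\ref{KAZH}. For $n\geq5$ the graph on $\{1,\dots,n-1\}$ whose edges are
the pairs with $|i-j|\geq2$ is connected. Hence $\fl=\fsl_n(\R)$, and we
conclude by Lemma~\ref{INTEG} and Proposition~\ref{DUAL}.

If $P$ is minimal, the action is ergodic and amenable \cite{ZIMMER}. Its orbits
are then those of a single ergodic transformation $T$ \cite{CFW}, and
$\delta x=T^{c(\delta,x)}x$ defines a cocycle $c$ with values in $\Z$. The
group $\widetilde\Delta$ has property (T), so it has no nonzero homomorphism to
$\Z$. If $c$ were cohomologous to zero, there would be a measurable function
$b$ with $b(Tx)=b(x)+1$. This is impossible, because an ergodic transformation
of a non-atomic space is conservative.
\end{proof}

\begin{rema}
Our method stops at rank two for a definite reason. No nonzero vector of the
adjoint module of $\fsl_3(\R)$ commutes with an admissible subalgebra. We do not
know whether the left and right action on $\widetilde{\SL}_3(\R)$ of a product
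of two lattices is cocycle superrigid.
\end{rema}

\section{Irrational tori}

Let $\Omega_n\subset\PP(\R^n)$ be the set of lines $[v]$ whose coordinates are
linearly independent over $\Q$. The quotient $\R/(\Z v_1+\dots+\Z v_n)$ is an
\emph{irrational torus of rank $n$}. It is the leaf space of a codimension one
linear foliation of $T^n$. Two such spaces are diffeomorphic exactly when the
lines are in the same orbit of $\GL_n(\Z)$ \cite{IL,HMS}. We denote this
equivalence relation on $\Omega_n$ by $E_n$.

The relation $E_n$ also describes the isomorphism of Archimedean orders on
$\Z^n$. F.~Calderoni, D.~Marker, L.~Motto Ros and A.~Shani \cite{CMMS} raised
the question of the complexity of such classification problems. A.~Poulin
\cite{POULIN} proved that $E_n$ is not hyperfinite for $n\geq3$ and not
treeable for $n\geq4$.

\subsection{Comparison of ranks}
We say that $E_n$ \emph{reduces almost everywhere} to $E_m$ if there is a Borel
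map $\varphi$, from a conull Borel subset of $\Omega_n$ to $\Omega_m$, such that
$x\,E_n\,x'$ if and only if $\varphi(x)\,E_m\,\varphi(x')$. A Borel reduction is
such a map defined on the whole of $\Omega_n$.

\begin{theo}\label{BOREL}
Let $n\geq4$ and $m\geq2$. Then $E_n$ reduces almost everywhere to $E_m$ if and
only if $m$ is divisible by $\binom{n+d-1}{d}$ for some $d\geq1$.
\end{theo}

\begin{proof}
Let $\varphi$ be a reduction. We may assume that its domain is invariant.

We first construct a cocycle. For $y\in\Omega_m$, let $K_y$ be the algebra of
rational $m\times m$ matrices that have $y$ as an eigenline. The eigenvalue
gives an injective morphism $K_y\to\R$, so $K_y$ is a real number field. There
are countably many pairs formed by such an algebra and such a morphism, and
$\SL_n(\Z)$ is ergodic on $\Omega_n$. After moving $\varphi(x)$ inside its
class, we may therefore suppose that the pair attached to $\varphi(x)$ is a
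fixed one, $K\to\R$.

Then $\varphi$ takes values in $\PP(W)$, where
$W=\Q^m\otimes_K\R\subset\R^m$ is the corresponding eigenspace. An element of
$\GL_m(\Z)$ that maps one value of $\varphi$ to another commutes with $K$, and
it fixes a value only if it belongs to $K$. Let $\Lambda\subset\PGL_K(\Q^m)$ be
the image of the centralizer of $K$ in $\GL_m(\Z)$. The equation
$\varphi([\gamma v])=c(\gamma,v)\varphi([v])$ defines a cocycle of $\SL_n(\Z)$
on $\R^n$ with values in $\Lambda$. By Corollary~\ref{LINEAR}(2), there are a
homomorphism $\rho\colon\SL_n(\Z)\to\Lambda$ and a measurable map
$\psi\colon\R^n\to\PP(W)$ with
$$\psi(v)\in\Lambda\,\varphi([v]),\qquad\psi(\gamma v)=\rho(\gamma)\psi(v).$$

Every rational representation of $\SL_n(\Z)$, $n\geq3$, agrees on a subgroup of
finite index with an algebraic representation of $\SL_n$ \cite[\S16]{BMS}. We
apply this after restricting scalars from $K$ to $\Q$, and use that the
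algebraic group $\SL_n$ is simply connected. We find that, on a subgroup
$\Gamma$ of finite index, $\rho$ is the projectivization of an algebraic
representation $\pi$ of $\SL_n$ on the $K$-vector space $\Q^m$.

Let $H\subset\SL_n(\R)$ be the stabilizer of $e_1$. The map
$F(g)=\pi(g)\inv\psi(ge_1)$ is defined on $\Gamma\backslash\SL_n(\R)$, and
$F(gh)=\pi(h)\inv F(g)$ for $h\in H$. So $F$ sends the Haar measure to a
$\pi(H)$-invariant probability measure on $\PP(W)$. The group $H$ is generated
by unipotent one-parameter subgroups, whose only recurrent points in $\PP(W)$
are fixed points. Hence $F$ is $H$-invariant. By Proposition~\ref{MAUTNER} it
is a constant $[w]$, where $w$ is fixed by $H$.

The only irreducible modules with a nonzero $H$-fixed vector are the
$\Sym^d(\R^n)$. Therefore $\psi(v)=[\sum_dw_d(v)]$, where $w_d$ is a
homogeneous polynomial map of degree $d$ into the isotypic component of type
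$\Sym^d$. For almost every $v$ and $t$, the point $\psi(tv)$ lies in the
countable set $\Lambda\varphi([v])$. So only one $w_d$ is nonzero. We have
$d\geq1$, since otherwise a conull set would lie in a single class of $E_n$.

The isotypic component is defined over $K$, so it is contained in the real span
of a $K$-subspace of $\Q^m$. No point of $\Omega_m$ lies in a proper rational
subspace, hence this component is the whole of $W$. Thus
$\dim\Sym^d(\R^n)=\binom{n+d-1}{d}$ divides $\dim W$, which divides $m$.

Conversely, let $m=r\binom{n+d-1}{d}$, and identify $\Z^m$ with
$\Sym^d(\Z^n)\otimes\Z^r$. Fix $w\in\R^r$ with algebraically independent
coordinates, and put $\varphi([v])=[v^d\otimes w]$. This map is equivariant for
$\GL_n(\Z)$, and it takes almost every point into $\Omega_m$. Its image lies in
a Veronese variety $Y$. For each $g\in\GL_m(\Z)$ with $gY\neq Y$, the set of
$x$ such that $g\varphi(x)\in Y$ is null, and we discard it.

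If $gY=Y$, then $g(u\otimes w)=Tu\otimes w$ for all $u$, where
$T=c\,\Sym^d(h)$ for some $h\in\GL_n(\R)$ and $c\in\R$. Write $g$ in blocks
$g_{ij}$, so that $\sum_jg_{ij}w_j=w_iT$. Algebraic independence gives
$g_{ij}=0$ for $i\neq j$ and $g_{ii}=T$. Thus $T$ is an automorphism of
$\Sym^d(\Z^n)$. In particular $h$ preserves the rational points of $\PP(\R^n)$,
and we can scale it to a primitive integer matrix. Then $\Sym^d(h)$ is
primitive too, so $c=\pm1$ and $h\in\GL_n(\Z)$. Hence $\varphi$ is a reduction.
\end{proof}

\begin{coro}
For $n\geq4$, neither of the relations $E_n$ and $E_{n+1}$ is Borel reducible to
the other. Moreover $E_n$ is not Borel reducible to $E_m$ for any $m<n$.
\end{coro}

\begin{proof}
The number $\binom{n+d-1}{d}$ equals $n$ for $d=1$, and exceeds $n+1$ for
$d\geq2$.
\end{proof}

\end{document}
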